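\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\ball}{\mathbb B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L_\kappa}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Convergence of Allen--Cahn systems with general potentials and of their arbitrarily high-order rescaled ETD Runge--Kutta schemes to multiphase mean curvature flow}
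\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Energy dissipative schemes for Allen--Cahn equations are meant to reproduce the motion of interfaces. With three or more phases there is no comparison principle, and even the exact equation was known to produce the expected motion only for special potentials or under an unproved hypothesis on the energy. We remove both restrictions. For a general multi-well potential and well-prepared data, solutions of the Allen--Cahn system converge to multiphase mean curvature flow on every time interval on which that flow is calibrated. This includes smooth planar networks with triple junctions and smooth double bubbles in space. We then prove the same for the rescaled exponential time differencing Runge--Kutta (ETDRK) schemes of every order $r$. On time intervals of length $T/\eps^2$, the error in the phases and in the original energy is at most $C\tau^r+\eta(\eps)$. Here $C$ is independent of the interface width $\eps$ and the step size $\tau$, and $\eta(\eps)\to0$ does not depend on $\tau$. No relation between $\tau$ and $\eps$ is required. The proof combines a high-order balance law for the original energy with a stability estimate for interfaces that does not use equipartition of energy.
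\end{abstract}

\noindent\textbf{Key words.} Allen--Cahn system, exponential time differencing Runge--Kutta method, original energy dissipation, multiphase mean curvature flow, sharp interface limit.

\smallskip
\noindent\textbf{MSC codes.} 65M12, 65M15, 35K57, 53E10, 49Q20.

\section{Introduction}

Grain growth and other processes with several competing phases are commonly simulated with a vector-valued phase variable. We study the Allen--Cahn system
\begin{equation}\label{AC}
u_t=\eps^2\Delta u+f(u)\quad\text{in }\Omega\times(0,\infty),\qquad u(\cdot,0)=u^0,\qquad f=-\nabla F,
\end{equation}
for $u$ with values in $\R^m$. The set $\Omega$ is a flat $d$-dimensional torus, or a smooth bounded domain in $\R^d$ with the homogeneous Neumann condition. The potential $F:\R^m\to[0,\infty)$ is smooth, and we assume only that
\begin{equation}\label{F}
\{F=0\}=\{a_1,\dots,a_K\},\quad K\ge2,\qquad u\cdot\nabla F(u)>0\quad\text{for }|u|\ge\beta
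\end{equation}
with some $\beta>0$. The system obeys the \emph{maximum bound principle} (MBP): the ball $\ball=\{|u|\le\beta\}$ is invariant. It is also the $L^2$ gradient flow of the \emph{original energy}
\[
E(u)=\int_\Omega\Big(\frac{\eps^2}2|\nabla u|^2+F(u)\Big)\dd x .
\]
For small $\eps$ the solution divides $\Omega$ into phases $u\approx a_i$. The scaled energy $E_\eps=E/\eps$ approximates the area of the interfaces, weighted by the surface tensions
\begin{equation}\label{sigma}
\sigma_{ij}=d_F(a_i,a_j),\qquad d_F(a,b)=\inf\Big\{\int_0^1\sqrt{2F(\gamma)}\,|\gamma'|\dd\theta:\ \gamma(0)=a,\ \gamma(1)=b\Big\};
\end{equation}
see Baldo \cite{Baldo}. In the slow time $s=\eps^2t$ the interfaces are expected to follow \emph{multiphase mean curvature flow}: each moves with normal velocity equal to its mean curvature, and the tensions balance at triple junctions.

Much work has gone into time discretizations that keep the MBP and the decay of $E$. The ETDRK schemes of orders one and two keep both for all step sizes \cite{DJLQ,FuYang}, and third-order dissipative schemes were found in \cite{FSY}. Quan, Wang, Zheng and Zhou \cite{QWZZ} reached every order for the scalar equation by rescaling the interpolation polynomial. Their schemes satisfy the MBP unconditionally and dissipate $E$ under a step restriction independent of $\eps$. The construction was carried over to matrix-valued equations in \cite{LQW}, and the energy analysis was extended to general equilibrium-preserving ETDRK methods in \cite{QZZ}.

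These properties do not by themselves say that the computed interfaces move correctly. Energy stable schemes can slow them down considerably \cite{XLWB}. The error bound in \cite{QWZZ} has the form $Ce^{Ct}\tau^r$, and interfaces need a time $t\sim\eps^{-2}$ to travel a fixed distance. For scalar equations the exponential factor can be avoided through spectral estimates \cite{FP,KNS,BMO,AL} or comparison arguments \cite{NV}; see also \cite{LQTW} for the dependence on $\eps$ in Strang splitting. For general systems with triple junctions neither tool is available.

The difficulty is already present for the exact equation. In the scalar case the sharp interface limit is classical \cite{ESS,Ilmanen}. For three phases it was derived formally by Bronsard and Reitich \cite{BR} in 1993. Laux and Simon \cite{LS} proved convergence for general potentials under the hypothesis that the time-integrated energies converge to the energy of the limit. A hypothesis of the same kind appears in the analysis of thresholding schemes \cite{LO}. Fischer and Marveggio \cite{FM} obtained unconditional convergence, with rate $\eps^{1/2}$, for a class of potentials subject to additional structural conditions. Hensel and Laux \cite{HLvar} introduced varifold solutions with a weak--strong uniqueness property. They proved convergence to such solutions for the scalar equation, where the two terms of the energy are asymptotically equal (equipartition), but not for systems. To our knowledge, unconditional convergence for general potentials has remained open.

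In this paper we prove it, up to the first singularity of the limiting flow, both for \eqref{AC} and for the schemes of \cite{QWZZ}. Let $\bar u(s)$ be a multiphase mean curvature flow on $[0,T]$ that is calibrated in the sense of Fischer, Hensel, Laux and Simon \cite{FHLS}, and let $\bar E(s)$ be its interfacial energy. For every potential satisfying \eqref{F} and for well-prepared data, Theorem~\ref{thm:stab} shows that the exact solutions and their energies converge to $\bar u$ and $\bar E$. Theorem~\ref{thm:main} shows that the rescaled ETDRK scheme of order $r$ satisfies
\begin{equation}\label{intro}
\max_{\eps^2t_n\le T}\Big(\|u^n-\bar u(\eps^2t_n)\|_{L^1(\Omega)}+\big|E_\eps(u^n)-\bar E(\eps^2t_n)\big|\Big)\le C\tau^r+\eta(\eps)
\end{equation}
for all $\tau\le\tau_0$, where $\tau_0$ and $C$ are independent of $\eps$, and $\eta(\eps)\to0$ is independent of $\tau$.

There are two new steps. First, apart from an initial layer, the residual of the scheme is bounded by $\tau^r$ times the square root of the energy it dissipates. It therefore does not accumulate in time. Second, we let $\eps\to0$ \emph{before} comparing with the smooth flow. At fixed $\eps$, the relative energy method \cite{FLS,FM} needs functions of $u$ that detect all types of interface at once, and this restricts $F$. In the limit, interfaces of different types are disjoint, so each can be treated with its own function $d_F(a_i,\cdot)$, as in Baldo's lower bound. We record the outcome as the positivity of one matrix of measures. We then show that this positivity suffices for the relative energy computation of \cite{FLS,FHLS}.

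Section~\ref{sec:scheme} introduces the schemes and proves their energy balance. Section~\ref{sec:limit} treats the sharp interface limit of approximate solutions and derives \eqref{intro}. Section~\ref{sec:ex} gives examples, and Section~\ref{sec:concl} concludes.

\section{Original energy balance of rescaled ETDRK methods}\label{sec:scheme}

We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $\|g\|_J=(\int_J\|g(t)\|^2\dd t)^{1/2}$ for a time interval $J$. Put
\[
\cL=\eps^2\Delta-\kappa,\qquad \cN(u)=f(u)+\kappa u,
\]
where the stabilizing constant $\kappa>0$ is fixed so that
\begin{equation}\label{kappa}
|\cN(u)|\le\kappa\beta\qquad\text{for }u\in\ball .
\end{equation}
Every sufficiently large $\kappa$ will do. Indeed, $u\cdot f(u)\le-c<0$ in a shell $\beta-c\le|u|\le\beta$, so $|u+f(u)/\kappa|\le|u|$ there for large $\kappa$. On the rest of $\ball$ the bound is clear for large $\kappa$.

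Let $t_n=n\tau$ and $I_n=[t_n,t_{n+1}]$. Fix $r\ge1$ and, for $0\le j<r$, nodes $0=c_{j,0}<\dots<c_{j,j}\le1$. Let $\Pi_j$ be polynomial interpolation in time at the points $t_n+c_{j,k}\tau$. Given $u^n$, set $w_0\equiv u^n$ and define on $I_n$, for $j=0,\dots,r-1$,
\begin{equation}\label{scheme}
\begin{gathered}
P_j=\Pi_j\cN(w_j),\qquad \alpha_j(x)=\min\Big\{1,\frac{\kappa\beta}{\max_{t\in I_n}|P_j(x,t)|}\Big\},\\
\partial_tw_{j+1}=\cL w_{j+1}+\alpha_jP_j,\qquad w_{j+1}(t_n)=u^n .
\end{gathered}
\end{equation}
The new value is $u^{n+1}=w_r(t_{n+1})$. This is the rescaled ETDRK$r$ scheme of \cite{QWZZ}, with the Euclidean norm in place of the absolute value (compare \cite{LQW}). Since $\alpha_jP_j$ is a polynomial in $t$, each stage is given explicitly by $\varphi$-functions of $\cL$.

Throughout, $u^0\in H^1(\Omega)\cap C(\bar\Omega)$ takes values in $\ball$. The heat semigroup is an averaging operator and $|\alpha_jP_j|\le\kappa\beta$. As in \cite{QWZZ}, Duhamel's formula therefore gives
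\[
|w_{j+1}(t)|\le e^{-\kappa(t-t_n)}\beta+\big(1-e^{-\kappa(t-t_n)}\big)\beta=\beta .
\]
So all stages lie in $\ball$, and $\alpha_0=1$. By \eqref{kappa}, the same argument shows that $\ball$ is invariant for \eqref{AC}.

Let $W$ be the function on $[0,\infty)$ that equals $w_r$ on each $I_n$. It is continuous, and belongs locally in time to $H^1_tL^2_x\cap L^2_tH^2_x$. Its residual is
\[
R=W_t-\eps^2\Delta W-f(W)=\alpha_{r-1}P_{r-1}-\cN(W).
\]
Differentiating the energy gives the exact balance
\begin{equation}\label{balance}
\frac{\mathrm d}{\mathrm dt}E(W)=-\|W_t\|^2+(R,W_t)=-\frac12\|W_t\|^2-\frac12\|\eps^2\Delta W+f(W)\|^2+\frac12\|R\|^2 .
\end{equation}
Without its last term, this is De Giorgi's characterization of a gradient flow (see \cite{SS}). Our aim is to bound the total contribution of that term.

In this section $C$ depends only on $\Omega$, $F$, $\beta$, $\kappa$, $r$ and the nodes. We use the following fact, obtained by testing with $z_t$. If $M$ is $\eps^2\Delta$ or $\cL$, then
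\begin{equation}\label{maxreg}
z_t=Mz+g\ \text{ on }J,\quad z=0\text{ at the left end of }J\qquad\Longrightarrow\qquad\|z_t\|_J\le\|g\|_J .
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $1\le b\le3$, and let $y$ solve \eqref{AC} with an initial value in $H^1(\Omega)\cap C(\bar\Omega;\ball)$. Then, for $1\le t\le b$ and $1\le k\le r$,
\[
\|y_t(t)\|_{L^\infty}\le C,\qquad\|\partial_t^k\cN(y(t))\|\le C\|y_t\|_{[0,b]} .
\]
\end{lemma}

\begin{proof}
The heat semigroup is bounded and analytic on $C(\bar\Omega)$ (see \cite{Lunardi}; for large times use its exponential convergence to the mean). Hence the operators $(t\Delta)^ke^{t\Delta}$ are bounded on this space uniformly in $t>0$. The same bounds hold for $\eps^2\Delta$, with constants independent of $\eps$. The function $Y(t,\theta)=y(\theta t)$ satisfies
\[
Y(t,\theta)=e^{\theta t\eps^2\Delta}y(0)+\theta\int_0^te^{\theta(t-t')\eps^2\Delta}f(Y(t',\theta))\dd t'
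\]
and is smooth in $\theta$ \cite[Section 3.4]{Henry}. Differentiate $k$ times at $\theta=1$. Gronwall's inequality and induction on $k$ give $t^k\|\partial_t^ky(t)\|_{L^\infty}\le C$ for $0<t\le3$ and $k\le r+1$.

Write $y_k=\partial_t^ky$. By these bounds and the chain rule,
\begin{equation}\label{faa}
|\partial_t^kf(y)|+|\partial_t^k\cN(y)|\le C\sum_{l=1}^k|y_l|\qquad\text{for }\tfrac12\le t\le b,\ 1\le k\le r.
\end{equation}
Fix $\frac12=b_1<\dots<b_{r+1}=\frac34$. Let $\zeta(t)$ be smooth, zero near $b_k$ and one for $t\ge b_{k+1}$. Then $z=\zeta y_k$ solves $z_t=\eps^2\Delta z+\zeta\partial_t^kf(y)+\zeta'y_k$. By \eqref{maxreg} and \eqref{faa},
\[
\|y_{k+1}\|_{[b_{k+1},b]}\le C\sum_{l=1}^k\|y_l\|_{[b_k,b]} .
\]
Thus $\|y_k\|_{[3/4,b]}\le C\|y_t\|_{[0,b]}$ for $1\le k\le r+1$. The embedding of $H^1(\frac34,b)$ into $C[\frac34,b]$ and \eqref{faa} finish the proof.
\end{proof}

\begin{theorem}\label{thm:balance}
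Suppose that \eqref{F} and \eqref{kappa} hold. There are $\tau_0\in(0,1]$ and $C$, independent of $\eps$ and $u^0$, such that for $\tau\le\tau_0$
\begin{equation}\label{decay}
E(u^{n+1})-E(u^n)\le-\tfrac12\|W_t\|_{I_n}^2\qquad(n\ge0)
\end{equation}
and, with $n_0=\lceil1/\tau\rceil$,
\begin{equation}\label{defect}
\int_0^\infty\|R\|^2\dd t\le C\tau^{2r}E(u^0)+C\tau^2\big(E(u^0)-E(u^{n_0})\big).
\end{equation}
\end{theorem}

\begin{proof}
\emph{Part I. Reduction to interpolation errors.} Fix $n$ and set $\tn g=\big\|\max_{t\in I_n}|g(\cdot,t)|\big\|$. Then $\|g\|_{I_n}\le\sqrt\tau\,\tn g$. If $g(t_n)=0$, then also $\tn g\le\sqrt\tau\,\|g_t\|_{I_n}$. The operator $\Pi_j$ is bounded for this norm and reproduces polynomials of degree $j$. Taylor's formula therefore gives
\begin{equation}\label{interp}
\tn{g-\Pi_jg}\le C\tau^k\int_{I_n}\|\partial_t^{k+1}g\|\dd t,\qquad0\le k\le j .
\end{equation}
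Define
\[
q_j=\tn{\cN(W)-\Pi_j\cN(W)},\qquad g_j=\tn{\alpha_jP_j-\cN(W)},
\]
so that $g_0=q_0$ and $g_{r-1}=\tn R$. Since $|\cN(W)|\le\kappa\beta$, at every point $x$ we have
\[
(1-\alpha_j)\max_{I_n}|P_j|=\Big(\max_{I_n}|P_j|-\kappa\beta\Big)^+\le\max_{I_n}|P_j-\cN(W)| .
\]
As $\cN$ is Lipschitz on $\ball$, it follows that
\[
g_j\le2\tn{P_j-\cN(W)}\le2q_j+C\tn{w_j-W}.
\]
For $j\ge1$ the difference $z=w_j-W$ vanishes at $t_n$ and solves $z_t=\cL z+\alpha_{j-1}P_{j-1}-\alpha_{r-1}P_{r-1}$. By \eqref{maxreg}, $\tn z\le\tau(g_{j-1}+g_{r-1})$. Hence $g_j\le2q_j+C\tau(g_{j-1}+g_{r-1})$. We iterate this inequality and absorb the term $C\tau g_{r-1}$, taking $\tau_0$ small. The result is
\begin{equation}\label{star}
\|R\|_{I_n}\le\sqrt\tau\,\tn R\le C\sqrt\tau\sum_{j=0}^{r-1}\tau^{r-1-j}q_j .
\end{equation}

\emph{Part II. Energy decay.} By \eqref{interp} with $k=0$, we have $q_j\le C\sqrt\tau\,\|W_t\|_{I_n}$. Therefore
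\begin{equation}\label{low}
\|R\|_{I_n}\le C\tau\|W_t\|_{I_n}\qquad(n\ge0).
\end{equation}
The first identity in \eqref{balance} now gives \eqref{decay} for small $\tau_0$.

\emph{Part III. The high-order bound.} Let $n\ge n_0$ and $J_n=[t_{n-n_0},t_{n+1}]$. This interval has length at most $3$ and starts at least one time unit before $I_n$. Let $y$ be the exact solution on $J_n$ with $y(t_{n-n_0})=u^{n-n_0}$. (Restarted exact solutions are a standard device in long-time error analysis; see \cite{LuO}.) The difference $z=W-y$ solves $z_t=\eps^2\Delta z+f(W)-f(y)+R$ with zero initial value. Gronwall's inequality and \eqref{maxreg} give
\begin{equation}\label{restart}
\max_{J_n}\|z\|+\|z_t\|_{J_n}\le C\|R\|_{J_n}.
\end{equation}
On $I_n$, Lemma~\ref{lem:smooth} bounds $|y_t|$, so
\[
\big|\partial_t\big(\cN(W)-\cN(y)\big)\big|=\big|\cN'(W)z_t+\big(\cN'(W)-\cN'(y)\big)y_t\big|\le C(|z_t|+|z|).
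\]
Apply \eqref{interp} with $k=j$ to $\cN(y)$, and with $k=0$ to $\cN(W)-\cN(y)$. Lemma~\ref{lem:smooth} and \eqref{restart} yield
\[
q_j\le C\tau^{j+1}\|y_t\|_{J_n}+C\sqrt\tau\,\|R\|_{J_n}\le C\tau^{j+1}\|W_t\|_{J_n}+C\sqrt\tau\,\|R\|_{J_n}.
\]
By \eqref{star},
\[
\|R\|_{I_n}^2\le C\tau^{2r+1}\|W_t\|_{J_n}^2+C\tau^2\|R\|_{J_n}^2 .
\]
Almost every time belongs to at most $n_0+1\le3/\tau$ of the intervals $J_n$. Sum over $n_0\le n<N$, and use \eqref{low} for $n<n_0$:
\[
\|R\|_{[0,t_N]}^2\le C\tau^{2r}\|W_t\|_{[0,t_N]}^2+C\tau\|R\|_{[0,t_N]}^2+C\tau^2\|W_t\|_{[0,t_{n_0}]}^2 .
\]
The middle term is absorbed for small $\tau_0$. The other two are bounded by \eqref{decay}, since $E\ge0$. Letting $N\to\infty$ proves \eqref{defect}.
\end{proof}

\begin{remark}
Inequality \eqref{decay} is the analogue for systems of the energy law in \cite{QWZZ}. The new estimate is \eqref{defect}. It holds on the whole time axis and assumes no further regularity of the solution. Its last term involves only the energy lost during the first two units of time.
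\end{remark}

\section{Sharp interface limit for general multi-well potentials}\label{sec:limit}

We now work in the slow time $s\in[0,T]$. An \emph{approximate solution} is a function $v_\eps\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$ with values in $\ball$ that satisfies the boundary condition. We set
\[
h_\eps=\Delta v_\eps-\eps^{-2}\nabla F(v_\eps),\qquad\rho_\eps=\partial_sv_\eps-h_\eps,\qquad\delta_\eps^2=\eps\int_0^T\|\rho_\eps\|^2\dd s .
\]
Exact solutions of \eqref{AC} give $\delta_\eps=0$. As in \eqref{balance},
\begin{equation}\label{DG}
E_\eps(v_\eps(s))+\frac\eps2\int_0^s\big(\|\partial_sv_\eps\|^2+\|h_\eps\|^2\big)=E_\eps(v_\eps(0))+\frac\eps2\int_0^s\|\rho_\eps\|^2 .
\end{equation}

For a partition $\chi=(\chi_1,\dots,\chi_K)$ of $\Omega$ into sets of finite perimeter, given by their indicator functions, let
\[
E_0(\chi)=\sum_{i<j}\sigma_{ij}\,\cH^{d-1}\big(\Omega\cap\partial^*\{\chi_i=1\}\cap\partial^*\{\chi_j=1\}\big).
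\]
Note that $\sigma_{ij}>0$ for $i\ne j$, since the wells are isolated. We use Baldo's lower bound \cite{Baldo}: for functions $z_\eps\in H^1(\Omega;\ball)$,
\begin{equation}\label{baldo}
z_\eps\to\sum_i\chi_ia_i\ \text{ in }L^1(\Omega)\qquad\Longrightarrow\qquad\liminf_{\eps\to0}E_\eps(z_\eps)\ge E_0(\chi).
\end{equation}

\subsection{Calibrated flows}

A vector field $B$ on $\bar\Omega\times[0,T]$ is called \emph{admissible} if $B$ and $\nabla B=(\partial_lB_k)_{k,l}$ are continuous and $B$ is tangent to $\partial\Omega$. The following notion is that of \cite{FHLS}, with the regularity of the partition made explicit.

\begin{definition}\label{def:cal}
For $s\in[0,T]$, let $\Gamma(s)$ be relatively closed in $\Omega$, and let $\Omega\setminus\Gamma(s)$ be the disjoint union of open sets $\Omega_1(s),\dots,\Omega_K(s)$ of finite perimeter. Assume that $|\{\dist(\cdot,\Gamma(0))<h\}|\le Ch$ for $h>0$. Let $I_{ij}(s)=\Omega\cap\partial^*\Omega_i(s)\cap\partial^*\Omega_j(s)$, with unit normal $n_{ij}$ pointing into $\Omega_j(s)$, and put $d_{ij}=\min\{1,\dist(\cdot,I_{ij}(s))\}$.

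This family is a \emph{calibrated flow} if there are admissible fields $B$ and $\xi_1,\dots,\xi_K$, with $\xi_i\in C^1(\bar\Omega\times[0,T])$, such that the following holds for all $i\ne j$. Here $\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij}$, $\dot\xi_{ij}=\partial_s\xi_{ij}+(B\cdot\nabla)\xi_{ij}$, and $c,C>0$ are constants.
\begin{itemize}
\item[(C1)] The flow of $B$ carries $\Omega_i(0)$ onto $\Omega_i(s)$.
\item[(C2)] $\xi_{ij}=n_{ij}$ on $I_{ij}(s)$, and $|\xi_{ij}|\le1-c\,d_{ij}^2$.
\item[(C3)] $|B\cdot\xi_{ij}+\dv\xi_{ij}|+|\dot\xi_{ij}+(\nabla B)^{\mathsf T}\xi_{ij}|\le Cd_{ij}$, and $|\xi_{ij}\cdot\dot\xi_{ij}|\le Cd_{ij}^2$.
\end{itemize}
We write $\bar\chi_i(s)$ for the indicator function of $\Omega_i(s)$, and set $\bar u=\sum_i\bar\chi_ia_i$ and $\bar E(s)=E_0(\bar\chi(s))$.
\end{definition}

We quote the existence of calibrations. It is a statement about the sharp interface flow and involves $F$ only through the numbers $\sigma_{ij}$.

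\begin{theorem}[\cite{FHLS,HLbubble}]\label{thm:cal}
Suppose that $\sigma_{ij}=|q_i-q_j|$ for the vertices $q_1,\dots,q_K$ of a nondegenerate simplex in $\R^{K-1}$. Consider a strong solution of multiphase mean curvature flow on $[0,T]$ that is either a bounded network with triple junctions in $\R^2$, in the sense of \cite{FHLS}, or a double bubble in $\R^3$ with $K=3$, in the sense of \cite{HLbubble}. Then there are compactly supported fields $B,\xi_i$, with the regularity above, that satisfy \textup{(C2)} and \textup{(C3)}.
\end{theorem}

For $K=3$ the hypothesis on $\sigma$ is the strict triangle inequality. It also holds for equal tensions and any $K$.

Such a strong solution is a calibrated flow in every $\Omega$ that contains its interfaces. Indeed, multiplying the fields by a cutoff function equal to one near the interfaces preserves (C2) and (C3). On $I_{ij}$ the length $|\xi_{ij}|$ is maximal, so $-\dv\xi_{ij}$ is the mean curvature there. By (C3), $B\cdot n_{ij}$ is then the normal velocity. Thus $\bar\chi_i$ solves the transport equation with the Lipschitz field $B$, which gives (C1).

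\subsection{Limits of approximate solutions}

We recall the structure of a partition $\chi$ of $\Omega\times(0,T)$ into sets of finite perimeter \cite[Section 4.4]{AFP}. There are pairwise disjoint Borel sets $\Sigma_{ij}$, $i<j$, with unit normals $\nu_{ij}\in\R^{1+d}$ pointing from phase $i$ to phase $j$, such that for all continuous functions $g_1,\dots,g_K$
\begin{equation}\label{structure}
\sum_ig_i\,D\chi_i=\sum_{i<j}(g_j-g_i)\,\nu_{ij}\,\cH^d\llcorner\Sigma_{ij}.
\end{equation}
Here $D=(\partial_0,\partial_1,\dots,\partial_d)$ and $\partial_0=\partial_s$. We put $Q_s=\bar\Omega\times[0,s)$.

The next proposition needs no smooth limiting flow.

\begin{proposition}\label{prop:limit}
Suppose that \eqref{F} holds. Let $v_\eps$, $\eps\to0$, be a sequence of approximate solutions with $E_\eps(v_\eps(0))$ bounded and $\delta=\limsup\delta_\eps<\infty$. Along a subsequence,
\[
v_\eps\to v=\sum_i\chi_ia_i\ \text{ in }C([0,T];L^1(\Omega)),\qquad E_\eps(v_\eps(s))\to E_*(s)\ \text{ for every }s,
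\]
where $\chi$ is a partition of finite perimeter in $\Omega\times(0,T)$.

Moreover, there are a finite measure $\fm$ on $\bar\Omega\times[0,T]$ and $\fm$-integrable functions $A=(A_{kl})_{0\le k,l\le d}$, $\omega$ and $p=(p_0,p')\in\R^{1+d}$ with the following properties. Let $A'=(A_{kl})_{1\le k,l\le d}$ and $\mu=\frac12(\operatorname{tr}A'+\omega)$.
\begin{itemize}
\item[\textup{(a)}] $p\,\fm=\sum_{i<j}\sigma_{ij}\nu_{ij}\,\cH^d\llcorner\Sigma_{ij}$, and $\int_{Q_s}\mu\dd\fm=\int_0^sE_*$ for every $s$.
\item[\textup{(b)}] The symmetric matrix $\begin{pmatrix}A&p\\p^{\mathsf T}&\omega\end{pmatrix}$ is positive semidefinite $\fm$-almost everywhere.
\item[\textup{(c)}] For every admissible field $B$ and every $s\in[0,T]$,
\[
E_*(s)\le E_*(0)+\frac{\delta^2}2+\int_{Q_s}\Big(-\frac12A_{00}+\mu\dv B-\nabla B:A'+\frac12B\cdot A'B\Big)\dd\fm .
\]
\end{itemize}
\end{proposition}

\begin{proof}
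\emph{Part I. Compactness.} This part is standard; compare \cite{Baldo,LS}. By \eqref{DG}, the quantities $E_\eps(v_\eps(s))$ and $\eps\int_0^T\|\partial_sv_\eps\|^2$ are uniformly bounded. The energy is a difference of two bounded monotone functions of $s$, so Helly's theorem provides $E_*$.

Let $\phi_i=d_F(a_i,\cdot)$. Then $|\phi_i(a)-\phi_i(a')|\le|a-a'|\max_{[a,a']}\sqrt{2F}$. By absolute continuity on almost all lines, for each $b\in\R^{1+d}$,
\begin{equation}\label{chain}
|b\cdot D(\phi_i\circ v_\eps)|\le\sqrt{2F(v_\eps)}\;|(b\cdot D)v_\eps|\qquad\text{a.e.}
\end{equation}
By the Cauchy--Schwarz inequality, $\phi_i\circ v_\eps$ is bounded in $BV(\Omega\times(0,T))$, in $L^\infty(0,T;BV(\Omega))$ and in $C^{1/2}([0,T];L^1)$. So a subsequence converges in $C([0,T];L^1)$.

The map $\Phi=(\phi_1,\dots,\phi_K)$ separates the wells. Choose a Lipschitz map $\Psi$ with $\Psi(\Phi(a_i))=a_i$ for all $i$. Since $\int_\Omega F(v_\eps)\le C\eps$ for all $s$, both $v_\eps-\Psi(\Phi(v_\eps))$ and the distance of $v_\eps$ from the wells tend to zero in $C([0,T];L^1)$. This proves the convergence of $v_\eps$. Finally, $\chi_i=(1-\phi_i(v)/\min_{j\ne i}\sigma_{ij})^+$ has bounded variation.

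\emph{Part II. The matrix inequality.} After a further extraction,
\[
\eps\,\partial_kv_\eps\cdot\partial_lv_\eps\rightharpoonup\hat A_{kl},\qquad\frac2\eps F(v_\eps)\rightharpoonup\hat\omega
\]
as measures on the compact set $\bar\Omega\times[0,T]$. Let
\[
\fm=\operatorname{tr}\hat A+\hat\omega+\sum_{i<j}\cH^d\llcorner\Sigma_{ij}.
\]
Let $A$ and $\omega$ be the densities of $\hat A$ and $\hat\omega$ with respect to $\fm$, and define $p$ by the first formula in (a). The measure $\mu\,\fm$ is the limit of the energy densities. Testing with functions of $s$ alone shows that its time marginal is $E_*(s)\dd s$. This proves (a).

For $b\in\R^{1+d}$ and $\lambda\in\R$, \eqref{chain} gives
\[
\eps|(b\cdot D)v_\eps|^2+2\lambda\,b\cdot D(\phi_i\circ v_\eps)+\lambda^2\frac2\eps F(v_\eps)\ge0 .
\]
In the limit we obtain, for each $i$, the following inequality between measures on $\Omega\times(0,T)$:
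\begin{equation}\label{measineq}
b\cdot\hat Ab+2\lambda\,b\cdot D(\phi_i\circ v)+\lambda^2\hat\omega\ge0 .
\end{equation}
Now restrict \eqref{measineq} to $\Sigma_{ij}$. Since $\phi_i(a_j)-\phi_i(a_i)=\sigma_{ij}$, formula \eqref{structure} shows that $D(\phi_i\circ v)=p\,\fm$ on this set. Taking densities, for rational $b$ and $\lambda$, proves (b) on $\Sigma_{ij}$. Outside the union of these sets we have $p=0$, and (b) follows from $A\ge0$ and $\omega\ge0$.

\emph{Part III. The energy inequality.} Let $B$ be admissible. Integration by parts gives, for almost every $s$,
\[
\eps\int_\Omega h_\eps\cdot(B\cdot\nabla)v_\eps=\int_\Omega\Big[\Big(\frac\eps2|\nabla v_\eps|^2+\frac{F(v_\eps)}\eps\Big)\dv B-\eps\sum_{k,l=1}^d\partial_lB_k\,\partial_kv_\eps\cdot\partial_lv_\eps\Big].
\]
The boundary terms vanish by the Neumann condition and the tangency of $B$. Insert
\[
-\tfrac12|h_\eps|^2\le h_\eps\cdot(B\cdot\nabla)v_\eps+\tfrac12|(B\cdot\nabla)v_\eps|^2
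\]
into \eqref{DG} and let $\eps\to0$. The set $Q_s$ is relatively open, so $\liminf\eps\int_0^s\|\partial_sv_\eps\|^2\ge\int_{Q_s}A_{00}\dd\fm$. The remaining integrals converge. Indeed, their integrands are dominated by a multiple of the energy density, whose limit charges no time slice. This proves (c).
\end{proof}

\subsection{Stability of calibrated flows}

Given a calibrated flow, we call data $z_\eps\in H^1(\Omega)\cap C(\bar\Omega;\ball)$ \emph{well prepared} if
\[
z_\eps\to\bar u(0)\ \text{ in }L^1(\Omega),\qquad E_\eps(z_\eps)\to\bar E(0).
\]
No rate is required. Such data always exist: take the recovery sequence of \cite{Baldo}, project it radially onto $\ball$, and smooth it. By \eqref{F} the projection does not increase the energy.

\begin{theorem}\label{thm:stab}
Suppose that \eqref{F} holds, and consider a calibrated flow on $[0,T]$. Let $v_\eps$, $\eps\to0$, be approximate solutions with well-prepared initial values, and let $\delta=\limsup\delta_\eps<\infty$. Then
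\begin{equation}\label{stab}
\limsup_{\eps\to0}\ \sup_{0\le s\le T}\Big(\|v_\eps(s)-\bar u(s)\|_{L^1}+\big|E_\eps(v_\eps(s))-\bar E(s)\big|\Big)\le C(\delta+\delta^2),
\end{equation}
where $C$ depends only on $\Omega$, $F$, $T$ and the calibrated flow.

In particular, let $u_\eps$ be the exact solutions of \eqref{AC} with well-prepared data. Then $u_\eps(s/\eps^2)\to\bar u(s)$ in $L^1(\Omega)$ and $E_\eps(u_\eps(s/\eps^2))\to\bar E(s)$, uniformly for $s\in[0,T]$.
\end{theorem}

\begin{proof}
Choose a sequence that realizes the upper limit, and apply Proposition~\ref{prop:limit} to it.

\emph{Part I. The relative energy.} Define
\[
\Lambda(s)=\sum_i\int_\Omega\chi_i\dv\xi_i\dd x,\qquad\cE(s)=E_*(s)-\Lambda(s).
\]
The divergence theorem and $|\xi_{ij}|\le1$ give $\Lambda(s)\le E_0(\chi(s))$. Hence $\cE\ge0$ by \eqref{baldo}. By (C2),
\begin{equation}\label{Ebar}
\bar E(s)=\sum_i\int_\Omega\bar\chi_i\dv\xi_i\dd x .
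\end{equation}
Thus $\bar E$ is continuous and $\cE(0)=0$.

From now on the symbols $\xi$, $\dv\xi$, $\partial_s\xi$, $\nabla\xi$ and $\dot\xi$ stand for the corresponding expressions in $\xi_{ij}$ on $\Sigma_{ij}$, and for zero outside these sets. By (C2) and (C3), at every point we have $|\xi|\le1$ and
\begin{equation}\label{cal}
(B\cdot\xi+\dv\xi)^2+|\dot\xi+(\nabla B)^{\mathsf T}\xi|^2+|\xi\cdot\dot\xi|\le C(1-|\xi|^2).
\end{equation}
Formula \eqref{structure} and property (a) give $\sum_i\xi_i\cdot\nabla\chi_i=-\xi\cdot p'\,\fm$. Therefore
\begin{equation}\label{intE}
\int_0^s\cE=\int_{Q_s}e\dd\fm,\qquad e=\mu-\xi\cdot p' .
\end{equation}
In the same way,
\begin{align}
\Lambda(s)-\Lambda(0)&=\sum_i\int_{\Omega\times(0,s)}\big(\dv\xi_i\,\partial_s\chi_i-\partial_s\xi_i\cdot\nabla\chi_i\big)\notag\\
&=\int_{Q_s}\big(-p_0\dv\xi+p'\cdot\partial_s\xi\big)\dd\fm .\label{dLambda}
\end{align}
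The first equality is justified by mollifying $\xi_i$ in time. It holds for every $s$ because $\chi$ is continuous in time with values in $L^1$.

Next let $Y_i$ be the field with components $\sum_l\partial_l(B_k\xi_{i,l}-\xi_{i,k}B_l)$. For smooth $g$ we have $\int_\Omega Y_i\cdot\nabla g=0$, because the matrix in parentheses is antisymmetric and $B,\xi_i$ are tangent to $\partial\Omega$. By strict approximation the same holds for $g\in BV(\Omega)$. Take $g=\chi_i(s)$, sum over $i$ and integrate in time:
\begin{equation}\label{null}
0=\int_{Q_s}p'\cdot\big(B\dv\xi-\xi\dv B+(\nabla B)\xi-(B\cdot\nabla)\xi\big)\dd\fm .
\end{equation}
We subtract \eqref{dLambda} from (c) and add \eqref{null}. This gives
\begin{equation}\label{rel}
\cE(s)\le\frac{\delta^2}2+\int_{Q_s}\big(S_1+S_2+e\dv B\big)\dd\fm,
\end{equation}
where
\begin{align*}
S_1&=-\tfrac12A_{00}+p_0\dv\xi+\tfrac12B\cdot A'B+(B\cdot p')\dv\xi,\\
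S_2&=-\nabla B:A'+p'\cdot(\nabla B)\xi-p'\cdot\dot\xi .
\end{align*}

\emph{Part II. A pointwise estimate.} Fix a point at which (b) holds. A positive semidefinite matrix is a Gram matrix. So there are vectors $X_0,\dots,X_d,Z\in\R^{d+2}$ with
\[
A_{kl}=X_k\cdot X_l,\qquad p_l=Z\cdot X_l,\qquad\omega=|Z|^2 .
\]
For $1\le l\le d$, let $\xi^l$ be the $l$th component of $\xi$, and put
\[
G_l=X_l-\xi^lZ,\qquad y_l=Z\cdot G_l=p_l-\omega\xi^l,\qquad|G|^2=\sum_{l=1}^d|G_l|^2 .
\]
Expanding the squares shows that
\begin{equation}\label{coer}
e=\tfrac12|G|^2+\tfrac12\omega(1-|\xi|^2)\ge0 .
\end{equation}
With $X_B=\sum_{l=1}^dB_lX_l$, we have
\[
S_1=-\tfrac12|X_0-Z\dv\xi|^2+\tfrac12|X_B+Z\dv\xi|^2 .
\]
Since $X_B+Z\dv\xi=\sum_lB_lG_l+(B\cdot\xi+\dv\xi)Z$, the bounds \eqref{cal} and \eqref{coer} give
\begin{equation}\label{XB}
|X_B+Z\dv\xi|^2\le Ce .
\end{equation}
To treat $S_2$, substitute $X_l=G_l+\xi^lZ$ and $p'=y+\omega\xi$. Then
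\[
\nabla B:A'=\sum_{k,l}\partial_lB_k\,G_k\cdot G_l+y\cdot(\nabla B)\xi+y\cdot(\nabla B)^{\mathsf T}\xi+\omega\,\xi\cdot(\nabla B)\xi,
\]
and consequently
\[
S_2=-\sum_{k,l}\partial_lB_k\,G_k\cdot G_l-y\cdot\big(\dot\xi+(\nabla B)^{\mathsf T}\xi\big)-\omega\,\xi\cdot\dot\xi .
\]
We have $|y|\le\sqrt\omega\,|G|$. By \eqref{cal} and \eqref{coer}, each of the three terms is bounded by $Ce$. Define $\mathcal D=|X_0-Z\dv\xi|^2=A_{00}-2p_0\dv\xi+\omega(\dv\xi)^2$. From \eqref{rel} and \eqref{intE} we conclude that
\begin{equation}\label{gron1}
\cE(s)+\frac12\int_{Q_s}\mathcal D\dd\fm\le\frac{\delta^2}2+C\int_0^s\cE .
\end{equation}

\emph{Part III. The error in the phases.} We use transported weights, as in \cite{FHLS}. Let $\vartheta(\cdot,0)=\min\{1,\dist(\cdot,\Gamma(0))\}$, and extend $\vartheta$ so that it is constant along the flow of $B$. Put $\vartheta_i=(1-2\bar\chi_i)\vartheta$. The flow is bi-Lipschitz and (C1) holds. Therefore $\vartheta_i$ is Lipschitz, $\partial_s\vartheta_i+B\cdot\nabla\vartheta_i=0$, and
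\begin{equation}\label{theta}
\vartheta\le Cd_{ij}\quad(i\ne j),\qquad|\{\vartheta(\cdot,s)<h\}|\le Ch\quad(h>0).
\end{equation}
Define
\[
\cB(s)=\sum_i\int_\Omega(\chi_i-\bar\chi_i)\vartheta_i\dd x=\sum_i\int_\Omega|\chi_i-\bar\chi_i|\,\vartheta\dd x .
\]
Then $\cB(0)=0$. The function $\bar\chi_i\vartheta_i$ is transported by $B$. So integration by parts and \eqref{structure} give
\[
\cB(s)=\sum_i\int_0^s\!\!\int_\Omega(\chi_i-\bar\chi_i)\vartheta_i\dv B+\sum_{i<j}\int_{\Sigma_{ij}\cap Q_s}\frac{\vartheta_j-\vartheta_i}{\sigma_{ij}}\,(p_0+B\cdot p')\dd\fm .
\]
On $\Sigma_{ij}$, \eqref{theta} and (C2) imply $|\vartheta_j-\vartheta_i|\le C(1-|\xi|^2)^{1/2}$. Moreover,
\[
p_0+B\cdot p'=Z\cdot(X_0-Z\dv\xi)+Z\cdot(X_B+Z\dv\xi).
\]
By \eqref{coer} and \eqref{XB}, the last integrand is at most $C\sqrt e\,(\sqrt{\mathcal D}+\sqrt e\,)\le\frac12\mathcal D+Ce$. Adding \eqref{gron1}, we obtain
\[
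\cE(s)+\cB(s)\le\frac{\delta^2}2+C\int_0^s(\cE+\cB).
\]
Gronwall's inequality yields $\cE+\cB\le C\delta^2$ on $[0,T]$.

\emph{Part IV. Conclusion.} By \eqref{theta}, $\sum_i\|\chi_i-\bar\chi_i\|_{L^1}\le Ch+\cB/h$ for every $h>0$. Take $h=\delta$, or let $h\to0$ if $\delta=0$. This gives $\|v(s)-\bar u(s)\|_{L^1}\le C\delta$. Since $v_\eps\to v$ in $C([0,T];L^1)$, the first term in \eqref{stab} is bounded as claimed.

By \eqref{Ebar},
\[
|E_*(s)-\bar E(s)|\le\cE(s)+C\sum_i\|\chi_i(s)-\bar\chi_i(s)\|_{L^1}\le C(\delta+\delta^2).
\]
For $s'\le s\le s''$, \eqref{DG} shows that
\[
E_\eps(v_\eps(s''))-\tfrac12\delta_\eps^2\le E_\eps(v_\eps(s))\le E_\eps(v_\eps(s'))+\tfrac12\delta_\eps^2 .
\]
Apply this with $s',s''$ in a finite partition of $[0,T]$, let $\eps\to0$, and then refine the partition. The continuity of $\bar E$ gives the uniform bound for the second term in \eqref{stab}.
\end{proof}

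\begin{remark}
Equipartition would mean $\operatorname{tr}A'=\omega$. It is not used: the term $\frac12\omega(\dv\xi)^2$ enters the two squares in $S_1$ with opposite signs. Nor is any information needed about the transition profiles or the inner structure of a junction. Theorem~\ref{thm:stab} also shows that the energy convergence assumed in \cite{LS} holds as long as the flow is calibrated.
\end{remark}

\begin{remark}
Proposition~\ref{prop:limit} holds for every $T$, and so also through singularities. With $\delta=0$, properties (a)--(c) define a weak solution of multiphase mean curvature flow. The proposition gives its existence for any initial partition of finite perimeter. The proof of Theorem~\ref{thm:stab} gives its agreement with a calibrated flow from the same initial partition. This is in the spirit of \cite{HLvar} and of weak--strong uniqueness for measure-valued solutions \cite{BDS}. We make no claim of uniqueness after a singularity.
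\end{remark}

\subsection{Convergence analysis of the rescaled ETDRK schemes}

\begin{theorem}\label{thm:main}
Suppose that \eqref{F} and \eqref{kappa} hold. Let $r\ge1$, and let $\tau_0$ be as in Theorem~\ref{thm:balance}. Consider a calibrated flow on $[0,T]$ and well-prepared data $u^0=u^0_\eps$. There are a constant $C$ and a function $\eta(\eps)$, with $\eta(\eps)\to0$ as $\eps\to0$, such that the solution of the rescaled ETDRK$r$ scheme \eqref{scheme} satisfies
\[
\max_{\eps^2t_n\le T}\Big(\|u^n-\bar u(\eps^2t_n)\|_{L^1(\Omega)}+\big|E_\eps(u^n)-\bar E(\eps^2t_n)\big|\Big)\le C\tau^r+\eta(\eps)
\]
for all $\tau\in(0,\tau_0]$. Neither $C$ nor $\eta$ depends on $\tau$, and $C$ does not depend on $\eps$. In particular, the scheme converges to the calibrated flow along every sequence $(\eps,\tau)\to(0,0)$.
\end{theorem}

\begin{proof}
Denote the left-hand side by $\mathrm{err}(\eps,\tau)$. Consider any sequence $\eps\to0$ with step sizes $\tau_\eps\to\tau_*\in[0,\tau_0]$. The function $v_\eps(s)=W(s/\eps^2)$ is an approximate solution with $\rho_\eps(s)=\eps^{-2}R(s/\eps^2)$. By \eqref{defect},
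\begin{equation}\label{deltabound}
\delta_\eps^2\le\frac1\eps\int_0^\infty\|R\|^2\dd t\le C\tau_\eps^{2r}E_\eps(u^0)+C\big(E_\eps(u^0)-E_\eps(u^{n_0})\big).
\end{equation}
Since $t_{n_0}\le2$, inequality \eqref{decay} gives
\[
\|u^{n_0}-u^0\|^2\le2\|W_t\|^2_{[0,t_{n_0}]}\le4E(u^0)=O(\eps).
\]
Hence $u^{n_0}\to\bar u(0)$ in $L^1$. By \eqref{baldo}, $\liminf E_\eps(u^{n_0})\ge\bar E(0)=\lim E_\eps(u^0)$. So the last term in \eqref{deltabound} tends to zero, and $\delta\le C\tau_*^r$. Since $\tau_*\le1$, Theorem~\ref{thm:stab} yields
\begin{equation}\label{seq}
\limsup_{\eps\to0}\mathrm{err}(\eps,\tau_\eps)\le C_*\tau_*^r,
\end{equation}
with $C_*$ independent of the sequence.

Now define
\[
\eta(\eps)=\sup_{0<\tau\le\tau_0}\big(\mathrm{err}(\eps,\tau)-C_*\tau^r\big)^+ .
\]
This is finite by the MBP and \eqref{decay}. If $\eta$ did not tend to zero, there would be $c>0$ and a sequence with $\mathrm{err}(\eps,\tau_\eps)\ge C_*\tau_\eps^r+c$. A subsequence along which $\tau_\eps$ converges would contradict \eqref{seq}.
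\end{proof}

\begin{remark}
The step size in the slow time is $\eps^2\tau$. Convergence thus holds as soon as this step is $o(\eps^2)$. For a fixed $\tau$ the error is $O(\tau^r)$ in the limit $\eps\to0$, although the number of steps tends to infinity.
\end{remark}

\section{Examples}\label{sec:ex}

In each case below, Theorems~\ref{thm:cal}, \ref{thm:stab} and~\ref{thm:main} apply to all strong planar network flows with interfaces inside $\Omega$. When $K=3$ they also apply to strong double bubble flows in three dimensions.

\subsection{General three-well potentials}
Let $F$ satisfy \eqref{F} with $K=3$, for instance $F(u)=\prod_{i=1}^3|u-a_i|^2$. Assume that $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$. This is the condition under which the tensions can balance at a junction with three positive angles. It is the setting of the formal analysis in \cite{BR}. The potential need not be symmetric, the wells may be degenerate, and the optimal transition profiles need not be unique.

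\subsection{The cubic-root potential}
Identify $\R^2$ with $\mathbb C$ and let $F(u)=|u^3-1|^2$. Then $u\cdot\nabla F(u)=6(|u|^6-\operatorname{Re}u^3)>0$ for $|u|>1$, so \eqref{F} holds with any $\beta>1$. The three tensions are equal by symmetry, and the limiting junctions have angles of $120^\circ$.

\subsection{The $K$-phase model with a sum constraint}
Let $F(u)=\sum_{i=1}^Ku_i^2(1-u_i)^2$ on the hyperplane $\sum_iu_i=1$. We identify this hyperplane isometrically with $\R^{K-1}$, placing the origin at $(1/K,\dots,1/K)$. The zeros of $F$ are the $K$ coordinate vectors. Its quartic part is positive away from the origin, so \eqref{F} holds for large $\beta$. By permutation symmetry all tensions are equal, so Theorem~\ref{thm:cal} applies for every $K$.

\section{Conclusions}\label{sec:concl}

The Allen--Cahn system with a general multi-well potential converges to multiphase mean curvature flow as long as that flow is calibrated, with no hypothesis on the energy at positive times. The rescaled ETDRK schemes of \cite{QWZZ} reproduce this limit to order $r$, with a constant independent of the interface width. The link between the two results is the balance law for the original energy. Theorem~\ref{thm:stab} uses nothing else about the scheme, so it applies to any method whose approximate solutions have a small defect $\delta_\eps$.

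Several questions remain open. Our compactness argument gives no rate for $\eta(\eps)$, whereas \cite{FM} obtains a rate for its class of potentials. The initial data must be well prepared, and past a singularity we obtain only a weak solution. Finally, we have not analyzed the additional defect caused by discretization in space.

\end{document}
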